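\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{thrmx}{Theorem}
\renewcommand{\thethrmx}{\Alph{thrmx}}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{ques}[thrm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
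\newcommand{\kk}{\mathbf{k}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MR}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathsf{H}}

\title[Numerical Lefschetz theorems for nef classes]{Numerical Lefschetz theorems for nef classes in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Deligne's hard Lefschetz theorem from ample to nef line bundles. Let $L$ be a nef line bundle on a smooth projective $n$-fold over an algebraically closed field of any characteristic. If the numerical dimension of $L$ on every subvariety $V$ is at least $2\dim V-n$, then $L$ satisfies the hard Lefschetz theorem on $\ell$-adic cohomology in all degrees, and the Lefschetz hyperplane theorem with torsion coefficients. No semiampleness or liftability is assumed. We also treat products of different nef classes and bound their kernels.

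Two ingredients replace the missing Hodge theory and the missing contraction. The first is a positivity theorem for motivated cycles, deduced from the hard Lefschetz theorem on projective bundles over large powers. The second is a numerical form of Artin's vanishing theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $\kk$. Fix a prime $\ell$ invertible in $\kk$, and let $H^*(X)$ be the \'etale cohomology with coefficients in $K=\overline{\QQ}_\ell$. An ample line bundle $L$ controls $H^*(X)$ in two ways. By Deligne's hard Lefschetz theorem \cite[4.1.1]{De}, the maps
\[
L^j:H^{n-j}(X)\longrightarrow H^{n+j}(X)
\]
are isomorphisms. By the weak Lefschetz theorem, $X$ and a divisor in $|L|$ have the same cohomology in degrees below $n-1$.

On the boundary of the ample cone both statements can fail. Hu and Xiao \cite[Question 1.1]{HX} asked, over $\CC$, for a description of the complete intersections that are hard Lefschetz classes. We study this problem over any field and in every degree.

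\begin{ques}
Can the Lefschetz theorems for a nef line bundle, or for a product $\LL=L_1\cdots L_m$ of nef line bundles, be read off from intersection numbers?
\end{ques}

\subsection{Previous results}
For a semiample $L$ over $\CC$, de Cataldo and Migliorini \cite{dCM} proved that hard Lefschetz holds exactly when the associated morphism is semismall. The weak Lefschetz theorem for semismall maps is due to Goresky and MacPherson \cite{GM}. Products of semiample classes over $\CC$ were treated by Hu, Shang and Xiao \cite{HSX}, and their kernels by Hu \cite{Hu}.

For classes that are only nef, work has concentrated on degree two, following the solution by Shenfeld and van Handel \cite{SvH} of the corresponding problem for polytopes. Hu and Xiao \cite{HX} described the kernel for an ordered class of supercritical collections, and proposed a picture in higher degree \cite[Section 7.4]{HX}. Hu \cite{Hu} completed the supercritical case in degree two over $\CC$. He also reduced mixed statements to statements about one class in any Lefschetz module, crediting a related criterion to Li and Zheng.

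There are two obstacles to going further. A nef class defines no morphism, so neither the decomposition theorem nor Artin's vanishing theorem applies to it. And the arguments for nef classes rest on the Hodge--Riemann relations, which in characteristic $p$ are the subject of Grothendieck's standard conjecture of Hodge type \cite{Gr}; see \cite{Anc} for background. The second obstacle is already present for the transcendental part of $H^2$ of a threefold.

\subsection{The main results}
For a subvariety $V\subset X$, a nef class $L$ and an ample class $A$, put
\[
\nd_V(L)=\max\{\nu: L^\nu\cdot A^{\dim V-\nu}\cdot V>0\}.
\]
This does not depend on $A$. We call $L$ \emph{numerically semismall} if
\[
\nd_V(L)\geq 2\dim V-n\quad\text{for every subvariety }V\subset X.
\]

\begin{thrmx}\label{thmA}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of any characteristic. Let $L$ be a numerically semismall nef line bundle on $X$.
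\begin{enumerate}
\item For every $j\geq 0$, the map $L^j:H^{n-j}(X)\to H^{n+j}(X)$ is an isomorphism.
\item Let $Y$ be the zero locus of a nonzero section of a positive power of $L$. Then $H^i(X,\ZZ/\ell^a)\to H^i(Y,\ZZ/\ell^a)$ is bijective for $i<n-1$ and injective for $i=n-1$.
\end{enumerate}
\end{thrmx}

The hypothesis is necessary for (1) in characteristic zero, for semiample $L$, and for $n\leq 3$. In every characteristic and dimension it is equivalent to the hard Lefschetz property on motivated classes modulo numerical equivalence, in the sense of Section \ref{sec real}. See Proposition \ref{converse}.

Part (1) is a case of a mixed statement. Let $L_1,\dots,L_m$ be nef line bundles, $m\geq1$. Write $\LL=L_1\cdots L_m$ and $L_I=\sum_{i\in I}L_i$. Fix $d\geq 0$. A subvariety $V$ of codimension $c\leq d/2$ is called \emph{$d$-deficient} if
\[
\nd_V(L_I)<|I|+d-2c\quad\text{for some nonempty }I\subset\{1,\dots,m\}.
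\]
Let $S^d_{\LL}\subset H^d(X)$ be the sum of the images of the Gysin maps $H^{d-2c}(\widetilde V)\to H^d(X)$, where $\widetilde V$ runs over smooth alterations of $d$-deficient subvarieties.

\begin{thrmx}\label{thmB}
In any characteristic,
\[
\dim\ker\big(\LL:H^d(X)\to H^{d+2m}(X)\big)\leq\dim S^d_{\LL}.
\]
Consequently:
\begin{enumerate}
\item If there is no $d$-deficient subvariety, then $\LL$ is injective on $H^d(X)$. If also $m=n-d$, then $\LL$ is a hard Lefschetz class on $H^d(X)$.
\item Suppose that $d=2c$ and that every $d$-deficient subvariety $V$ has codimension $c$. Then the cycles $\LL\cdot V$ have degree zero. If they vanish in cohomology, the kernel is spanned by the classes $[V]$. They do vanish when the $L_i$ are semiample or $\operatorname{char}\kk=0$.
\end{enumerate}
\end{thrmx}

Part (2) of Theorem \ref{thmA} follows from a bound on cohomological dimension, in which singularities are allowed.

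\begin{thrmx}\label{thmC}
Let $X$ be a projective scheme over $\kk$, let $D$ be a nef effective Cartier divisor, and let $U=X\setminus D$. For every torsion \'etale sheaf $F$ on $U$,
\[
H^i(U,F)=0\quad\text{for}\quad i>\max_{V\not\subset D}\big(2\dim V-\nd_V(D)\big).
\]
\end{thrmx}

The key ingredient for Theorem \ref{thmB} is a substitute for Hodge theory. Following Andr\'e \cite{And}, call a class \emph{motivated} if it can be produced by algebraic correspondences and inverses of Lefschetz isomorphisms (Section \ref{sec mot}). Intersection numbers of motivated classes form a $\QQ$-subalgebra $R\subset K$.

\begin{thrmx}\label{thmD}
There is a ring homomorphism $\chi:R\to\RR$ such that
\[
(-1)^k\,\chi\Big(\int_X L^{n-2k}x^2\Big)\geq 0
\]
for every smooth projective $X$ over $\kk$, every ample $L$, and every motivated class $x\in H^{2k}(X)$ with $2k\leq n=\dim X$ and $L^{n-2k+1}x=0$.
\end{thrmx}

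For algebraic $x$ the integral is rational, and this is the non-strict form of Grothendieck's inequality. We need all motivated classes, because adjoints of correspondences are not known to be algebraic.

The proof of Theorem \ref{thmD} turns a sign violation into a non-real eigenvalue on primitive cohomology. On a high power of the variety, the phase of this eigenvalue oscillates quickly as the polarization varies. Integrating along a $\PP^1$-bundle then produces an exact cancellation, against Deligne's theorem. The use of hard Lefschetz on projective bundles as a source of positivity goes back to Bloch and Gieseker \cite{BG}.

\subsection*{Organization}
Section \ref{sec prel} collects preliminary material. Theorem \ref{thmD} is proved in Section \ref{sec pos}. Section \ref{sec supp} contains an abstract support theorem, which is applied in Section \ref{sec hard} to prove Theorems \ref{thmB} and \ref{thmA}(1). Section \ref{sec weak}, which is independent of Sections \ref{sec pos}--\ref{sec hard}, proves Theorems \ref{thmC} and \ref{thmA}(2). Section \ref{sec ex} gives examples and discusses the converse.

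\section{Preliminaries}\label{sec prel}

\subsection{Conventions}
A \emph{variety} is smooth, connected and projective. A \emph{subvariety} is an integral closed subscheme. An \emph{alteration} of a subvariety $V\subset X$ is a morphism $h:\widetilde V\to X$ from a variety which is generically finite onto $V$. Alterations exist by \cite{dJ}. A \emph{polarization} is an ample line bundle, and products carry the sum of the polarizations. We suppress Tate twists and many pullbacks.

A class is \emph{algebraic} if it is a $\QQ$-linear combination of classes of subvarieties. A linear map or bilinear form on cohomology groups is \emph{algebraic} if it is induced by an algebraic class on the product. For finite direct sums this is required of each entry. These notions are stable under composition and transposition.

\begin{lem}\label{mixed}
Let $A,B$ be ample rational classes on a variety $Z$ and let $N\geq1$. Then $BA^N$ is injective on $H^{\dim Z-N-1}(Z)$.
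\end{lem}
\begin{proof}
Take a smooth hyperplane section $Y$ for a multiple of $B$. Up to a scalar, the map is restriction to $Y$, followed by $A^N$ on $Y$, followed by the Gysin map. The first and last are injective in these degrees by weak Lefschetz, and the second by hard Lefschetz.
\end{proof}

\subsection{Vector bundles}
For $E$ of rank $e$, let $\pi:\PP(E)\to X$ be the bundle of rank one quotients and let $\xi=c_1(\OO(1))$. A class $z$ on $\PP(E)$ vanishes if $\pi_*(\xi^az)=0$ for all $a\geq0$. The Segre classes $s_m(E)=\pi_*\xi^{e-1+m}$ satisfy
\begin{equation}\label{segre}
\log s(E)=\sum_{d\geq1}(d-1)!\,\ch_d(E).
\end{equation}

\begin{lem}\label{bundles}
Let $L$ be ample, and let $\gamma_i\in H^{2d_i}(X)$ be finitely many algebraic classes with $d_i\geq1$. There are integers $a,b,\mu\geq2$ and vector bundles $F_i^\pm$, each a quotient of a direct sum of positive powers of $L$, such that
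\[
\ch(F_i^\pm)=b\,e^{aL}\pm\mu\gamma_i/(d_i-1)!.
\]
\end{lem}
\begin{proof}
The Chern character identifies $K_0(X)_\QQ$ with the rational Chow ring. So for suitable $\mu$, each $\pm\mu\gamma_i/(d_i-1)!$ is the Chern character of an element of $K_0(X)$. Any vector bundle is a subbundle of $(L^a)^{\oplus b}$ once $a$ and then $b$ are large. Hence our element has the form $b'[L^{a'}]-[E]$ with $a'\geq1$ and $E$ a vector bundle. Take $(L^{a'})^{\oplus b'}\oplus\big((L^a)^{\oplus b}/E\big)$, with the same large $a,b$ for all the elements.
\end{proof}

\subsection{Numerical dimension}
The following construction is taken from \cite[Section 6.2]{HX}, where it is attributed to J.~Cao.

\begin{lem}\label{cao}
Let $V$ be an integral projective scheme, let $L$ be nef, and put $f=\dim V-\nd_V(L)$. There are a projective birational morphism $\widehat V\to V$ and a morphism $\phi:\widehat V\to\PP^f$ such that $L+\Theta$ is big and nef, where $\Theta=\phi^*\OO(1)$. If $V$ is smooth, we can take $\widehat V$ smooth.
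\end{lem}
\begin{proof}
Take $f+1$ general sections of a very ample $A$, and let $\widehat V$ be the closure of the graph of the resulting rational map. For smooth $V$ this is the blow-up of a smooth, possibly empty, base locus. The pushforward of $\Theta^f$ is $A^f$. Thus $(L+\Theta)^{\dim V}\geq L^{\dim V-f}A^f>0$.
\end{proof}

\subsection{Motivated classes}\label{sec mot}
A polarization $L$ of an $n$-fold $X$ defines an $\mathfrak{sl}_2$-triple $(L,\mathsf h,\Lambda)$ on $H^*(X)$, where $\mathsf h=i-n$ on $H^i(X)$. The operator $\Lambda$ is self-adjoint for the Poincar\'e pairing. For $2k\leq n$ put
\[
q(x,y)=(-1)^k\int_XL^{n-2k}xy\qquad(x,y\in H^{2k}(X)),
\]
and call $x$ \emph{primitive} if $L^{n-2k+1}x=0$.

Let $\MM^k(X)\subset H^{2k}(X)$ be the smallest family of $\QQ$-subspaces that contains $1\in H^0(\mathrm{pt})$ and is stable under all algebraic maps and all operators $\Lambda$. Its elements are the \emph{motivated} classes. Put $R=\MM^0(\mathrm{pt})$. The $\QQ$-algebra generated by $L$ and $\Lambda$ contains the projectors of the Lefschetz decomposition and the inverses of the Lefschetz isomorphisms, so these preserve motivated classes. The next lemma is essentially in \cite{And}.

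\begin{lem}\label{products}
On $X\times Y$, the operators $\mathsf h_X\otimes1$ and $\Lambda_X\otimes1$ preserve motivated classes, and hence so do the K\"unneth projectors. Exterior products and cup products of motivated classes are motivated. In particular, $R$ is a ring.
\end{lem}
\begin{proof}
We have $\mathsf h_X\otimes1=[L_X,\Lambda_{X\times Y}]$ and $-2\Lambda_X\otimes1=[\mathsf h_X\otimes1,\Lambda_{X\times Y}]$. Thus every operation used to produce a motivated class $x$ from $1$ can be tensored with the identity of $Y$. Applied to $y$, these operations produce $x\otimes y$.
\end{proof}

\section{Positivity from the hard Lefschetz theorem}\label{sec pos}

Until the last paragraph of this section we assume $\kk=\Fp$. We fix $\sqrt{-1}\in K$ and regard $\QQ(\sqrt{-1})$ also as a subfield of $\CC$.

\subsection{Non-real eigenvalues}

\begin{prop}\label{reality}
Let $(X,L)$ be a polarized $n$-fold, and let $x\in H^{2k}(X)$ be primitive with $j=n-2k\geq1$. If $\gamma\in H^{2j}(X)$ is algebraic and $\gamma x=\sqrt{-1}\,L^jx$, then $x=0$.
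\end{prop}
\begin{proof}
\emph{Step 1: a projective bundle.}
Twisting the bundle of Lemma \ref{bundles} by $L^{-a}$ gives a bundle $F$ with $\ch(F)=b+\mu\gamma e^{-aL}/(j-1)!$. Since $L\gamma x=\gamma^2x=0$, formula \eqref{segre} gives
\[
s(F)x=x+\mu\sqrt{-1}\,L^jx.
\]
Let $W=\PP(F)$ and $J=j+b-1=\dim W-2k$. We have $\pi_*(L^u\xi^vx)=L^us_{v-b+1}(F)x$, which vanishes if $u+v>J$. It follows that every monomial in $L,\xi$ of degree greater than $J$ kills $x$. It also follows that, for $A=tL+s\xi$,
\[
A^Jx=f(A)\,y,\qquad y=L^j\xi^{b-1}x,\qquad f(A)=\binom Jjt^js^{b-1}+\mu\sqrt{-1}\,s^J.
\]

Fix a rational $t_0>0$ such that $A_0=t_0L+\xi$ is ample. Let $\lambda=df_{A_0}/f(A_0)$, a real linear map from the plane spanned by $L,\xi$ to $\CC$. We have $\lambda(A_0)=J$, while $\lambda(L)$ is not real. So $\lambda$ is bijective.

\emph{Step 2: a large power.}
On $W^r$, denote the sum of the $r$ pullbacks of a divisor class by the same letter. Put $w=x^{\otimes r}$ and $N=Jr$. Every monomial in $L,\xi$ of degree greater than $N$ kills $w$, and
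\begin{equation}\label{power}
A^Nw=f(A)^r\,y_r,\qquad y_r=\frac{N!}{(J!)^r}\,y^{\otimes r}.
\end{equation}
Let $v,B$ be rational classes in the plane. Put $A_u=A_0+uv/r$ for $0\leq u\leq1$, and
\[
h_m=\sum_{i=0}^mA_0^iA_1^{m-i}=(m+1)\int_0^1A_u^m\,du.
\]
Differentiating the polynomial identity \eqref{power} in the direction $B$, we see that
\begin{equation}\label{cancel}
(Bh_{N-1}+rA_1^N)\,w=0
\end{equation}
holds as soon as
\begin{equation}\label{linear}
\int_0^1f(A_u)^{r-1}df_{A_u}(B)\,du+f(A_1)^r=0.
\end{equation}

We claim that \eqref{linear} has a solution with $A_1$, $B$ and $B+v$ all ample. Divide by $f(A_0)^r$ and let $r\to\infty$ with $v$ fixed. With $z=\lambda(v)$, the limit equation is $\lambda(B)(e^z-1)/z+e^z=0$, that is,
\[
\lambda(B)=\frac{z}{e^{-z}-1}.
\]
The right side has a pole at $2\pi\sqrt{-1}$. It therefore takes every sufficiently large value on the punctured unit disc about that point. So there is a real $v$ in a fixed bounded set for which the solution $B$ is an arbitrarily large positive multiple of $A_0$. Then $B$ and $B+v$ are ample, and this persists when we move $v$ to a nearby rational class.

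For this $v$, the real and imaginary parts of \eqref{linear} are two linear equations for $B$ with rational coefficients. For large $r$ they have a unique solution, which is rational and close to the solution of the limit equation. Also $A_1$ is ample for large $r$. This proves the claim.

\emph{Step 3: a $\PP^1$-bundle.}
Choose $e>0$ such that $eA_0$ and $eA_1$ are line bundles. Let $\rho:Z\to W^r$ be the projectivization of their direct sum, and put
\[
\eta=c_1(\OO_Z(1))/e,\qquad \beta=B+r(\eta-A_0).
\]
The class $\eta$ is ample. So is $\beta$, because $e\beta/r$ is the tautological class of the split $\QQ$-twisted bundle with ample summands $eB/r$ and $e(B+v)/r$.

Since $e\rho_*\eta^{m+1}=h_m$, we have
\[
e\rho_*(\beta\eta^N)=Bh_{N-1}+r(h_N-A_0h_{N-1})=Bh_{N-1}+rA_1^N.
\]
This kills $w$ by \eqref{cancel}. For $a\geq1$, the class $\rho_*(\beta\eta^{N+a})$ is a form of degree $N+a$ in $L,\xi$, so it kills $w$ too. Hence $\beta\eta^N\rho^*w=0$. The degree of $w$ is $\dim Z-N-1$, so Lemma \ref{mixed} gives $w=0$. Thus $x=0$.
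\end{proof}

\subsection{Perturbation of the Hodge--Riemann form}

\begin{lem}\label{frob}
Let $(X,L)$ be a polarized $n$-fold, and let $\delta\in H^{2j}(X)$ be algebraic with $1\leq j\leq n$. There are an ample vector bundle $E$ and positive integers $M,\sigma_0,\sigma_1,\dots$ such that
\[
s(E)=\sum_m\sigma_mL^m+M\delta.
\]
\end{lem}
\begin{proof}
Apply Lemma \ref{bundles} to the classes $\delta^uL^v$ with $u\geq1$, $v\geq0$ and $d_{uv}=ju+v\leq n$. We obtain $a,b,\mu$ and bundles $F^\pm_{uv}$. Let $F^0=(L^a)^{\oplus b}$ and $M=n!\,\mu$. Let $\Phi$ be the absolute Frobenius of $X$; on vector bundles, $\Phi^*$ multiplies $\ch_d$ by $p^d$. For a large integer $e$, put
\[
E_0=\bigoplus_{u,v}\ \bigoplus_{i=0}^e\big((\Phi^i)^*F^0\big)^{\oplus p^n}.
\]
This is a direct sum of positive powers of $L$, with exponents adding up to $O(p^e)$. So $s(E_0)=\sum\sigma_mL^m$ with positive integers $\sigma_m$, and the coefficient of $L^v$ in $s(E_0)^{-1}$ is an integer of size $O(p^{ev})$. Therefore
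\[
\log\big(1+M\delta\,s(E_0)^{-1}\big)=\sum_{u,v}m_{uv}\,\mu\,\delta^uL^v
\]
with integers $m_{uv}=O(p^{ev})$.

Since $d_{uv}>v$, for large $e$ we can write $|m_{uv}|=\sum_{i=0}^ec_{uvi}\,p^{id_{uv}}$ with digits $0\leq c_{uvi}<p^{d_{uv}}\leq p^n$. In the summand of $E_0$ indexed by $(u,v,i)$, replace $c_{uvi}$ copies of $(\Phi^i)^*F^0$ by $(\Phi^i)^*F_{uv}^\pm$, using the sign of $m_{uv}$. The resulting bundle $E$ is a quotient of a sum of ample line bundles. By \eqref{segre}, $s(E)=s(E_0)+M\delta$.
\end{proof}

A \emph{polarized space} is a finite list of triples $(X_a,L_a,k_a)$, where $L_a$ is a polarization and $0\leq2k_a\leq\dim X_a$. We identify it with $\HH=\bigoplus_aH^{2k_a}(X_a)$, equipped with the orthogonal sum $q$ of the forms of Section \ref{sec mot}. A vector is primitive, or motivated, if all its components are. The space is \emph{simple} if it consists of one triple $(W,L,k)$ with $k\geq1$.

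\begin{defn}
A symmetric algebraic form $B$ on $\HH$ is \emph{realizable} if there are a simple space $H^{2k}(W)$, algebraic maps $u:\HH\to H^{2k}(W)$ and $r:H^{2k}(W)\to\HH$, and $c\in\QQ_{>0}$ with the following properties. We have $ru=\mathrm{id}$, and for every primitive $v\in\HH$ the class $uv$ is primitive and
\[
q_W(y,uv)=c\,B(ry,v)\quad\text{for all }y\in H^{2k}(W).
\]
\end{defn}

We will use two formulas. Let $H^{2k}(Y)$ be simple, and let $X=Y\times Y'$ be a product of polarized varieties. If $x\in H^{2k}(Y)$ is primitive, the binomial theorem shows that $p_1^*x$ is primitive and
\begin{equation}\label{factor}
q_X(y,p_1^*x)=\kappa\,q_Y(y|_{Y\times\mathrm{pt}},x)
\end{equation}
for a positive integer $\kappa$ independent of $x,y$.

Now take $Y'=Y$, put $J=\dim X-2k\geq1$, and write $y_1,y_2$ for the restrictions of $y\in H^{2k}(X)$ to the two factors. For every algebraic bilinear form $C$ on $H^{2k}(Y)$ there is an algebraic class $\gamma_C\in H^{2J}(X)$ with
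\begin{equation}\label{double}
(-1)^k\!\int\gamma_C\,y\,p_2^*x=\kappa\,C(y_1,x),\qquad
(-1)^k\!\int\gamma_C\,y\,p_1^*x=\kappa\,C(x,y_2).
\end{equation}
Indeed, take $(-1)^k\kappa$ times the K\"unneth component in $H^J(Y)\otimes H^J(Y)$ of a cycle inducing $C$. This component is algebraic by the theorem of Katz and Messing \cite{KM} that the K\"unneth projectors are algebraic over $\Fp$.

\begin{prop}\label{realize}
For every symmetric algebraic form $\Gamma$ on a polarized space $\HH$, there is $\varepsilon\in\QQ_{>0}$ such that $q+\varepsilon\Gamma$ is realizable.
\end{prop}
\begin{proof}
We first realize $q$ with $c=1$. Choose $k\geq1$ with $k\geq k_a$ for all $a$, and let $X_a'=X_a\times(\PP^1\times\PP^1)^{k-k_a}$. Polarize each $\PP^1\times\PP^1$ by the sum of the two rulings. Their difference is killed by this polarization and has square $-2$. Let $\varpi$ be the product of these $k-k_a$ differences, and define
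\[
u_a(x)=x\otimes\varpi,\qquad r_a(y)=(-2)^{k_a-k}(\mathrm{pr}_{X_a})_*(y\varpi).
\]
These maps realize $q_{X_a}$ on $X_a'$, with constant $2^{k-k_a}$.

Let $Y=\prod_a(X_a')^4$, with projections $p_{ai}$ and inclusions $\iota_{ai}$ of the factors through a base point. By \eqref{factor}, the maps $p_{ai}^*u_a$ and $r_a\iota_{ai}^*$ realize $q_{X_a}$ on $Y$ with some constant $c_a$. By Lagrange's theorem there are rational numbers $t_{ai}$ with $c_a\sum_{i=1}^4t_{ai}^2=1$. Since $k\geq1$, the maps
\[
u(x)=\sum_{a,i}t_{ai}\,p_{ai}^*u_ax_a,\qquad (ry)_a=c_a\sum_it_{ai}\,r_a\iota_{ai}^*y
\]
satisfy $ru=\mathrm{id}$, and they realize $q$ with $c=1$.

Let $X=Y\times Y$, with polarization $L$, and let $\delta=\gamma_{r^*\Gamma}$. Put $u'v=p_1^*uv+p_2^*uv$ and $r'y=r(y_1+y_2)/2$. For primitive $v$, the class $u'v$ is primitive, and \eqref{factor} and \eqref{double} give
\begin{equation}\label{pert}
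(-1)^k\int_X(L^J+\varepsilon\delta)\,y\,u'v=2\kappa\,(q+\varepsilon\Gamma)(r'y,v).
\end{equation}
Take $E$ as in Lemma \ref{frob}, put $\varepsilon=M/\sigma_J$, and polarize $W=\PP(E)$ by $\xi$. For $m>J$ we have $s_m(E)u'v=0$, so $\pi^*u'v$ is primitive on $W$. Write $y\in H^{2k}(W)$ as $\sum_{a<\operatorname{rk}E}\xi^a\pi^*y^{(a)}$. The map $y\mapsto y^{(0)}$ is algebraic, and
\[
q_W(y,\pi^*u'v)=(-1)^k\int_Xs_J(E)\,y^{(0)}\,u'v.
\]
As $s_J(E)=\sigma_J(L^J+\varepsilon\delta)$, formula \eqref{pert} finishes the proof.
\end{proof}

\begin{prop}\label{nokernel}
Let $B$ be realizable on $\HH$, and let $S$ be an alternating algebraic form. If $v\in\HH$ is primitive and $(B+S)(y,v)=0$ for all $y\in\HH$, then $v=0$.
\end{prop}
\begin{proof}
Put $z=uv$ and $C=c\,r^*S$. Then $C(y,z)=-q_W(y,z)$ and $C(z,y)=q_W(y,z)$ for all $y\in H^{2k}(W)$. On $W\times W$ put $z_i=p_i^*z$. By \eqref{factor}, \eqref{double} and Poincar\'e duality,
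\[
\gamma_Cz_2=-L^Jz_1,\qquad\gamma_Cz_1=L^Jz_2.
\]
So the primitive class $x=z_1-\sqrt{-1}\,z_2$ satisfies $\gamma_Cx=\sqrt{-1}\,L^Jx$. By Proposition \ref{reality}, $x=0$. Hence $z=0$ and $v=rz=0$.
\end{proof}

\subsection{Towers}
We now encode motivated classes as solutions of linear systems with algebraic coefficients. This is an adaptation of the linearization trick used in operator algebras, as in \cite{HT}.

\begin{defn}
A \emph{tower} is a sequence of polarized spaces $(\HH_a,q_a)$ and primitive vectors $v_a\in\HH_a$, for $0\leq a\leq m$, with $\HH_0=H^0(\mathrm{pt})$ and $v_0=1$, such that for $a\geq1$:
\begin{itemize}
\item $\HH_{a-1}$ is a sublist of $\HH_a$, and $v_{a-1}$ is the projection of $v_a$;
\item there is an algebraic form $\Gamma_a$ on $\HH_a\times\HH_{a-1}$ with $q_a(y,v_a)=\Gamma_a(y,v_{a-1})$ for all $y\in\HH_a$.
\end{itemize}
\end{defn}

The second condition says that, for each new component $z\in H^{2k}(X)$ of $v_a$, the class $L^{\dim X-2k}z$ is the image of $v_{a-1}$ under an algebraic map. For the old components it is automatic. All the $v_a$ are motivated.

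\begin{lem}\label{adjoin}
Let $z\in H^{2i}(X)$ be motivated. Any tower can be extended so that $z$ is the image of the last vector under an algebraic map. Given a polarization, we can also arrange that the primitive components of $z$ are components of the last vector.
\end{lem}
\begin{proof}
Suppose that $z$ is already such an image, and write $z=\sum_sL^{i-s}z_s$ with $z_s\in H^{2s}(X)$ primitive and $s\leq\min(i,n-i)$. Then
\[
L^{n-2s}z_s=L^{n-i-s}\Big(z-\sum_{t<s}L^{i-t}z_t\Big).
\]
So $z_0,z_1,\dots$ can be adjoined one after another. After this, $\Lambda z$ is an algebraic image of the last vector. The classes satisfying the first assertion are therefore stable under $\Lambda$. They contain $1$ and are stable under linear combinations and algebraic maps, so they include all motivated classes.
\end{proof}

Given a vector $v$ in a polarized space, call a bilinear form \emph{negligible} for $v$ if it equals $B'+B''$, where $B',B''$ are algebraic, $B'(v,\cdot)=0$ and $B''(\cdot,v)=0$. We write $\equiv$ for congruence modulo negligible forms. If $\alpha,\beta$ are algebraic maps with $\alpha v=\beta v$, and $C$ is an algebraic form, then
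\begin{equation}\label{congr}
\alpha^*C\equiv\beta^*C,
\end{equation}
since the difference is $C(\alpha y-\beta y,\alpha x)+C(\beta y,\alpha x-\beta x)$.

\begin{lem}\label{negl}
Let $B$ be an algebraic form on the last space $\HH_m$ of a tower, with $B(v_m,v_m)=0$. After extending the tower, the pullback of $B$ is negligible for the last vector.
\end{lem}
\begin{proof}
Write $x_a$ for the projection of $x$ to $\HH_a$. Suppose that $B(y,x)$ depends on $x$ only through $x_a$, where $a\geq1$. By hard Lefschetz, the functional $B(v_m,\cdot)$ on $\HH_a$ equals $q_a(z,\cdot)$ for a motivated vector $z$. Extend the tower so that $z=\varphi(v)$, where $\varphi$ is algebraic and $v$ is the new last vector. Then
\[
B(y,x)\equiv q_a(\varphi y,x_a)\equiv\Gamma_a(\varphi y,x_{a-1}).
\]
Negligible forms stay negligible under extension. By descending induction on $a$ we reach $B(y,x)\equiv\psi(y)x_0$ with $\psi$ algebraic. Evaluating at $(v,v)$ gives $\psi(v)=0$, so this last form is negligible.
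\end{proof}

\subsection{Proof of Theorem \ref{thmD}}
Let $\Sigma\subset R$ be the set of values $q(z,z)$, where $z$ is a primitive motivated vector in a polarized space. It is closed under addition and contains all squares. It is stable under multiplication by rational squares, hence by $\QQ_{\geq0}$. The exterior product of two primitive classes is primitive, and $q$ is multiplicative on them up to a binomial coefficient. So $\Sigma$ is closed under multiplication.

\emph{Step 1: $-1\notin\Sigma$.}
Suppose that $q'(z,z)=-1$ for a primitive motivated $z$ in $(\HH',q')$. Let $C=q'\oplus q_0$ on $\HH'\oplus\HH_0$. By Lemmas \ref{adjoin} and \ref{negl}, there are a tower and an algebraic map $\varphi$ such that $\varphi(v_m)=(z,1)$ and $\varphi^*C$ is negligible for $v_m$.

Form the polarized space $\widetilde\HH=\HH'\oplus\HH_0\oplus\dots\oplus\HH_m$, with form $\widetilde q$ and elements $x=(x',x^0,\dots,x^m)$. Let $\Gamma$ be the symmetric part of the form $-\sum_{a\geq1}\Gamma_a(y^a,x^{a-1})$. By Proposition \ref{realize}, $B=\widetilde q+\varepsilon\Gamma$ is realizable for some $\varepsilon\in\QQ_{>0}$. Consider the nonzero primitive vector
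\[
\widetilde v=(z,v_0,\varepsilon v_1,\dots,\varepsilon^mv_m).
\]
For $a\geq1$, the form $q_a(y^a,x^a)-\varepsilon\Gamma_a(y^a,x^{a-1})$ vanishes at $x=\widetilde v$. Hence $B\equiv\alpha^*C$, where $\alpha(x)=(x',x^0)$. The map $\beta(x)=\varphi(\varepsilon^{-m}x^m)$ agrees with $\alpha$ at $\widetilde v$, and $\beta^*C$ is negligible for $\widetilde v$. By \eqref{congr}, $B$ is negligible.

Write $B=B'+B''$ accordingly, and put $\Delta=(B')^t+B''$. Then $\Delta(\cdot,\widetilde v)=0$, and the symmetric part of $\Delta$ is $B$. This contradicts Proposition \ref{nokernel}.

\emph{Step 2: a real point.}
We use a standard fact of real algebra \cite[Section 4.3]{BCR}. Suppose that a subset of a commutative ring contains the squares, is closed under sums and products, and omits $-1$. Then some homomorphism to a real closed field sends it to nonnegative elements. Let $\chi_1$ be such a homomorphism for $\Sigma\subset R$.

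We claim that each $\chi_1(\tau)$ lies between two rational numbers. Consider a tower and an index $a\geq1$. Apply Proposition \ref{realize} on $\HH_a\oplus\HH_{a-1}$ to the symmetric part of $-\Gamma_a$. The value of a realizable form on a primitive motivated vector lies in $\Sigma$. On the vector $(v_a,2\varepsilon^{-1}v_{a-1})$, using $\Gamma_a(v_a,v_{a-1})=q_a(v_a,v_a)$, this gives
\[
4\varepsilon^{-2}q_{a-1}(v_{a-1},v_{a-1})-q_a(v_a,v_a)\in\Sigma.
\]
By induction, $\chi_1(q_m(v_m,v_m))$ has a rational upper bound. By Lemma \ref{adjoin}, any $\tau\in R$ is a component of the last vector of a tower, and then $q_m(v_m,v_m)-\tau^2\in\Sigma$. This proves the claim.

On the elements of an ordered field that are bounded by rational numbers, the standard part is an order-preserving ring homomorphism to $\RR$. Let $\chi$ be its composite with $\chi_1$. This proves the theorem over $\Fp$.

\emph{Step 3: other fields.}
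The construction of a motivated class involves finitely many varieties, polarizations and algebraic classes. The latter are rational combinations of components of Chern characters of vector bundles. If $\operatorname{char}\kk=p$, spread these data out over a finitely generated $\mathbb F_p$-algebra and specialize to a geometric closed point. The specialization isomorphisms respect products, traces and Chern classes, and hence also $\Lambda$. So $R$ and $\Sigma$ for $\kk$ are contained, as subsets of $K$, in $R$ and $\Sigma$ for $\Fp$, and we restrict $\chi$. If $\operatorname{char}\kk=0$, comparison with singular cohomology gives $R=\QQ$, and the theorem follows from the classical Hodge--Riemann relations. \qed

\section{The support theorem}\label{sec supp}

\subsection{Lefschetz systems}
For a variety $Y$, take the $\QQ$-subalgebra of $H^*(Y)$ generated by divisor classes and tensor it with $\RR$. We obtain a finite-dimensional graded algebra $\mathcal A(Y)$ with $\mathcal A^1(Y)=N^1(Y)_\RR$.

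A \emph{Lefschetz module of degree $e$} on $Y$ is a finite-dimensional graded $\mathcal A(Y)$-module $M=\bigoplus_{k\geq0}M^k$ with an invariant symmetric form $(\,,)$. The form must pair $M^k$ perfectly with $M^{e-k}$ and trivially with the other degrees. For every ample real class $A$ and $2k\leq e$, we require that $A^{e-2k}:M^k\to M^{e-k}$ be bijective, and that
\[
(-1)^k(x,A^{e-2k}x)>0\quad\text{if } 0\neq x\in M^k\text{ and }A^{e-2k+1}x=0.
\]

We use the following result of Amini, Huh and Larson \cite[Corollary 1.11]{AHL}, stated there in terms of primitive parts of the perverse graded module. Its Hodge-theoretic antecedents are in the work of Cattani, Kaplan and Schmid \cite{CKS}.

\begin{thrm}\label{AHL}
Let $M$ be a Lefschetz module of degree $e$, let $L$ be nef, and let $s\geq0$. Then
\[
M_{L,s}=\frac{\ker L^{s+1}}{\ker L^s+L\ker L^{s+2}},
\]
with the form $(x,L^sy)$, is a Lefschetz module of degree $e-s$.
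\end{thrm}

\begin{defn}
A \emph{Lefschetz system of weight $t$ over $X$} assigns to each variety $Y\to X$ a Lefschetz module $G(Y)$ of degree $\dim Y+t$. To each $X$-morphism $g:Y'\to Y$ it assigns, functorially, a degree-preserving $\mathcal A(Y)$-linear map $g^*:G(Y)\to G(Y')$. Let $g_*$ be the adjoint of $g^*$. If $\dim Y-\dim Y'$ is $0$ or $1$, we require $g_*g^*$ to be multiplication by the class $g_*[Y']$.
\end{defn}

Let $L$ be a nef rational class on $X$. By Theorem \ref{AHL}, $G_{L,s}$ is a Lefschetz system of weight $t-s$, on which $L$ acts as zero.

Let $F^lG(Y)$ be the $\RR[L]$-submodule generated by all $x\in G^k(Y)$ such that, for some $s\geq0$,
\[
L^{s+1}x=0\quad\text{and}\quad 2\dim Y+t-2k-s\geq l.
\]
This is the perverse filtration of $L$, renumbered. It vanishes for large $l$. It is preserved by every $g_*$, and by $g^*$ when the dimensions agree. A divisor class maps $F^l$ into $F^{l-2}$.

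Call a class in $G(Y)$ \emph{divisorial} if it is a sum of classes $\iota_*y$, with $\iota:D\to Y$ and $\dim D=\dim Y-1$.

\begin{lem}\label{lift}
Suppose that every class in $G^k_{L,s}(Y)$ with $2\dim Y+t-2k-s\geq l$ is divisorial. Then $F^lG(Y)=\sum\iota_*F^lG(D)$, where the sum runs over all $\iota:D\to Y$ with $\dim D=\dim Y-1$.
\end{lem}
\begin{proof}
The right side is an $\RR[L]$-submodule of the left. Let $x\in G^k(Y)$ satisfy $L^{s+1}x=0$, with $l'=2\dim Y+t-2k-s\geq l$. By hypothesis, $x=\sum\iota_*y+x'$, where $y\in G^{k-1}(D)\cap\ker L^{s+1}$ and $x'\in\ker L^s+L\ker L^{s+2}$ has degree $k$. Then $y\in F^{l'}$ and $x'\in F^{l'+1}$. We conclude by descending induction on $l'$.
\end{proof}

Let $g:Y\to X$ have image $V$, and let $h:\widetilde V\to X$ be an alteration of $V$. Choose an alteration $Z$ of a component of $Y\times_V\widetilde V$ dominating $Y$, with projections $\pi:Z\to Y$ and $\rho:Z\to\widetilde V$. Then $\pi$ is generically finite, and
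\begin{equation}\label{through}
g_*=(\deg\pi)^{-1}h_*\rho_*\pi^*.
\end{equation}

\subsection{Descent to subvarieties}

\begin{thrm}\label{support}
Let $G$ be a Lefschetz system over $X$, let $L$ be a nef rational class on $X$, and let $g:Y\to X$ be a morphism of varieties.
\begin{enumerate}
\item If $l>2\dim Y-\nd_Y(g^*L)$, then $F^lG(Y)=\sum\iota_*F^lG(D)$, with the sum as in Lemma \ref{lift}.
\item For every $l$, we have $g_*F^lG(Y)\subset\sum h_*G(\widetilde V)$. The sum runs over alterations of subvarieties $V\subset X$ with $\dim V\leq\dim Y$ and $2\dim V-\nd_V(L)\geq l$.
\end{enumerate}
\end{thrm}
\begin{proof}
We use induction on $n=\dim Y$, for all $X,G,L$ at once. If $n=0$, then $G(Y)$ is concentrated in degree $t/2$, so $F^1G(Y)=0$ and both statements hold. Let $n\geq1$. For (1) we may take $X=Y$.

\emph{Step 1: positivity on singular divisors.}
Let $A$ be ample on $Y$, and let $\iota:D\to Y$ be an alteration of a prime divisor. Let $x\in G^k(Y)$, put $s=n-1+t-2k$, and suppose that $s\geq0$ and $A^{s+1}\iota^*x=0$. We claim that
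\begin{equation}\label{local}
(-1)^k(\iota^*x,A^s\iota^*x)\geq0.
\end{equation}
The class $\iota^*x$ defines an element of middle degree in $G_{A,s}(D)$. By Theorem \ref{AHL}, it suffices to show that this element is killed by an ample class $\eta$ of $D$. By duality, it suffices to show that $\iota_*(\eta z)=0$ for all $z\in G^{k-1}(D)\cap\ker A^{s+1}$.

Use the filtration defined by $A$. Then $z\in F^{n+1}G(D)$, and $\iota^*A$ is big. By (1) for $D$, the class $z$ is a sum of pushforwards of classes $z'\in F^{n+1}G(D')$ with $\dim D'=n-2$. We have $\eta z'\in F^{n-1}G(D')$. Apply (2) to $D'\to Y$ and $A$. Since $2\dim V-\nd_V(A)=\dim V\leq n-2$, the sum there is empty. Hence $\iota_*(\eta z)=0$, which proves \eqref{local}.

\emph{Step 2: statement (1) for big $L$.}
This step is modelled on Zariski's lemma and on the local Hodge index inequality of \cite{SvH,HX}. By Lemma \ref{lift}, it is enough to prove the following: if $L$ acts as zero on a system $G$ of weight $t$, and $a=n+t-2k\geq1$, then all classes in $G^k(Y)$ are divisorial.

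By Kodaira's lemma, $L=A+\sum_ie_i\,\iota_{i*}[D_i]$, with $A$ ample, $e_i>0$, and $\iota_i$ alterations of prime divisors. So $A$ acts on $G(Y)$ as $-\sum e_i\iota_{i*}\iota_i^*$. Let $x\in G^k(Y)$ be orthogonal to all divisorial classes for the nondegenerate form $(x,A^ay)$. Then $A^a\iota_i^*x=0$ for all $i$, and therefore $A^{a+1}x=0$. By \eqref{local},
\[
(-1)^k(x,A^ax)=-\sum_ie_i\,(-1)^k(\iota_i^*x,A^{a-1}\iota_i^*x)\leq0.
\]
The Hodge--Riemann relations force $x=0$, as required.

\emph{Step 3: statement (1) in general.}
Put $f=n-\nd_Y(L)$, so that $l>n+f$. Take $\pi:\widehat Y\to Y$ and $\Theta$ from Lemma \ref{cao}. Let $x\in G^k_{L,s}(Y)$ with $2n+t-2k-s\geq l$. On the system $G_{L,s}$ over $\widehat Y$ we have $(L+\Theta)^{f+1}=\Theta^{f+1}=0$. So $\pi^*x$ lies in the step $F^{l-f}$ of the filtration defined by $L+\Theta$. As $l-f>n$ and $L+\Theta$ is big, Step 2 shows that $\pi^*x$ is divisorial. So is $x=\pi_*\pi^*x$, and Lemma \ref{lift} applies.

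\emph{Step 4: statement (2).}
Let $V=g(Y)$. If $\dim V<n$, use \eqref{through} and the induction hypothesis for $\widetilde V$. Otherwise $g$ is an alteration of $V$. If $2n-\nd_V(L)\geq l$, there is nothing to prove. If not, then (1) applies, because $\nd_Y(g^*L)\geq\nd_V(L)$, and we use the induction hypothesis for the varieties $D$.
\end{proof}

\section{The hard Lefschetz theorem}\label{sec hard}

\subsection{Real motivated classes}\label{sec real}
Fix $\chi$ as in Theorem \ref{thmD}. Let $\MR^k(X)$ be the quotient of $\MM^k(X)\otimes_\QQ\RR$ by the kernel of the pairing $\chi(\int xy)$ with $\MM^{n-k}(X)$. Algebraic maps, the operators $\Lambda$, and the operators of Lemma \ref{products} descend to these quotients, since their transposes preserve motivated classes.

For a polarization $L$, put $w=e^Le^{-\Lambda}e^L$. If $y\in H^{n-j}(X)$ and $L^{j+1}y=0$, then
\[
w(L^iy/i!)=(-1)^iL^{j-i}y/(j-i)!.
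\]
On $H^{2k}(X)$ define $\langle x,y\rangle=(-1)^k\int x\cdot wy$. This form is symmetric, and $\langle x,x\rangle$ is a positive rational combination of the values of $q$ on the primitive components of $x$. As $w$ maps $\MM^k$ onto $\MM^{n-k}$, Theorem \ref{thmD} shows that $\chi\langle\,,\rangle$ is a Euclidean inner product on $\MR^k(X)$. Gram determinants of size greater than $b_{2k}(X)$ vanish in $R$, so $\dim\MR^k(X)\leq b_{2k}(X)$.

To reach all of $H^*(X)$ we add a parameter. Fix a polarized variety $(T,L_T)$ and an integer $0\leq t\leq\dim T$. Let $G_t^k(Y)\subset\MR^k(Y\times T)$ consist of the classes that have K\"unneth degree $t$ on $T$ and are killed by $\Lambda_T$. Their K\"unneth degree on $Y$ is $2k-t$. Equip $G_t(Y)$ with the form $\chi(\int xyL_T^{\dim T-t})$. The Lefschetz decomposition on $T$ gives
\begin{equation}\label{decomp}
\MR(Y\times T)=\bigoplus_t\ \bigoplus_{i=0}^{\dim T-t}L_T^i\,G_t(Y),
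\end{equation}
compatibly with all operations on $Y$.

\begin{lem}
$G_t$ is a Lefschetz system of weight $t$.
\end{lem}
\begin{proof}
The formal properties are inherited from cohomology. For a polarization $A$ of $Y$, the $\mathfrak{sl}_2$-action gives hard Lefschetz. An $A$-primitive element of $G_t(Y)$ is primitive for $A+L_T$, so the inner product above gives the Hodge--Riemann relations. Poincar\'e duality follows.

For real ample classes we use induction on $\dim Y$, the case of a point being covered already. Write $A=\sum a_i[Y_i]$ with $a_i>0$ and $Y_i$ smooth connected ample divisors. Suppose that $x\in G_t^k(Y)$ and $A^ax=0$, where $a=\dim Y+t-2k\geq1$. Each $x|_{Y_i}$ is then $A$-primitive, and $\sum a_i(x|_{Y_i},A^{a-1}x|_{Y_i})=0$. By induction all $x|_{Y_i}$ vanish. Thus $[Y_1]x=0$, and $x=0$ by the rational case. So hard Lefschetz holds on the whole ample cone, and the Hodge--Riemann relations follow by continuity.
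\end{proof}

\subsection{The kernel of a product}

\begin{prop}\label{realkernel}
Let $x\in\MR(X\times T)$ have K\"unneth degree $d$ on $X$, and suppose $\LL x=0$. Then $x$ is a sum of classes $(h\times1)_*y$, where $h:\widetilde V\to X$ is an alteration of a $d$-deficient subvariety, and $y$ has K\"unneth degree $d-2\codim V$ on $\widetilde V$.
\end{prop}
\begin{proof}
By \eqref{decomp} we may assume $x\in G_t^k(X)$ with $2k-t=d$. Let $\pi:P=\PP(L_1\oplus\dots\oplus L_m)\to X$. The class $\xi$ is nef and satisfies $\prod(\xi-L_i)=0$. So $\xi\sigma=\pm\LL$ for a class $\sigma$ which is a monic polynomial of degree $m-1$ in $\xi$.

Put $\widetilde x=\sigma\pi^*x$. Then $\pi_*\widetilde x=x$ and $\xi\widetilde x=0$. Hence $\widetilde x\in F^{2n-d}G_t(P)$ for the filtration defined by $\xi$. By Theorem \ref{support}(2), $\widetilde x$ is a sum of pushforwards from alterations of subvarieties $V'\subset P$ with
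\begin{equation}\label{badup}
2\dim V'-\nd_{V'}(\xi)\geq2n-d.
\end{equation}

Fix such a $V'$. Put $V=\pi(V')$, $c=\codim V$ and $e=\dim V'-\dim V$. The class $\xi-L_i$ is represented by the $i$-th coordinate hyperplane bundle. Let $I$ be the set of $i$ for which this divisor does not contain $V'$. Then $V'\subset\PP(\bigoplus_{i\in I}L_i)$, so $e<|I|$. Moreover $|I|\xi-L_I$ is effective on $V'$. With $\nu=\nd_V(L_I)$ and $A$ ample on $X$, we get
\[
(|I|\xi)^\nu\,\xi^eA^{\dim V-\nu}\cdot V'\geq L_I^\nu\,\xi^eA^{\dim V-\nu}\cdot V'>0.
\]
So $\nd_{V'}(\xi)\geq\nu+e$. By \eqref{badup}, $\nu\leq e+d-2c<|I|+d-2c$.

By \eqref{through}, the contribution of $V'$ to $x$ comes from an alteration of $V$, in K\"unneth degree $d-2c$. It vanishes if $2c>d$, and otherwise $V$ is $d$-deficient.
\end{proof}

\subsection{Return to $\ell$-adic cohomology}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $T=X$, and let $\mathcal E\subset\MR^n(X\times X)$ be the part of K\"unneth degree $d$ on the first factor. It is finite-dimensional, so finitely many alterations $h_i:\widetilde V_i\to X$ suffice in Proposition \ref{realkernel} for the kernel of $\LL$ on $\mathcal E$. Polarize all the varieties involved.

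For an algebraic correspondence $\varphi:H^*(Y)\to H^{*+2e}(Y')$, put $\varphi^\dagger=(-1)^ew_Y^{-1}\varphi^tw_{Y'}$. Since $w_{Y\times T}=w_Y\otimes w_T$, the map $\varphi^\dagger\otimes1$ is adjoint to $\varphi\otimes1$ for the inner products on $\MR$. Consider the endomorphism
\[
a=\LL^\dagger\LL+\sum_ih_{i*}(h_{i*})^\dagger
\]
of $H^d(X)$. An element of $\mathcal E$ killed by $a\otimes1$ lies in $\ker\LL$ and is orthogonal to the images of the maps $h_{i*}\otimes1$. It is therefore zero, and $a\otimes1$ is invertible on $\mathcal E$. Choose $g\in\RR[z]$ with $g(0)\neq0$ and $g(a\otimes1)=0$ on $\mathcal E$.

Let $\Delta_d\in H^d(X)\otimes H^{2n-d}(X)$ be the K\"unneth component of the diagonal $\Delta$. By the trace formula,
\[
\tr(a^r)=(-1)^d\int\Delta\cdot(a\otimes1)^r\Delta_d\in R\qquad(r\geq0).
\]
By Newton's identities, the characteristic polynomial of $a$ has coefficients in $R$. Let $\alpha_1,\dots,\alpha_b\in\CC$ be the roots of its image under $\chi$, so that $\chi(\tr a^r)=\sum_j\alpha_j^r$. The relation $g(a\otimes1)\Delta_d=0$ in $\mathcal E$ gives $\sum_jg(\alpha_j)\alpha_j^r=0$ for all $r\geq0$. Hence every $\alpha_j$ is a root of $g$, and so is nonzero. Thus $\chi(\det a)\neq0$, and $a$ is invertible on $H^d(X)$.

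It follows that $\ker\LL$ meets $\bigcap_i\ker(h_{i*})^\dagger$ trivially in $H^d(X)$. The latter space has codimension $\dim\sum_i\operatorname{im}h_{i*}\leq\dim S^d_\LL$. This proves the inequality, and (1) follows.

In (2), the space $S^d_\LL$ is spanned by the classes $[V]$ of the deficient subvarieties. For each of them $\nd_V(L_I)<|I|$ for some $I$, so $\LL\cdot V$ has degree zero. If these cycles vanish in cohomology, then $S^d_\LL\subset\ker\LL$, and equality follows by dimension. For semiample $L_i$, the cycle $\LL\cdot V$ is effective of degree zero, hence zero. Over $\CC$, its class is a limit of effective classes with degrees tending to zero, hence zero. The case of characteristic zero reduces to $\CC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(1)]
For $1\leq j\leq n$, take $L_1=\dots=L_j=L$ and $d=n-j$. For $V$ of codimension $c$ we have $|I|+d-2c\leq2\dim V-n$. So no subvariety is $d$-deficient, and Theorem \ref{thmB}(1) applies.
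\end{proof}

\section{The weak Lefschetz theorem}\label{sec weak}

We use Milnor excision for \'etale cohomology \cite[Theorem 5.4]{BM}, in the following form. Let $A\to B$ be a ring homomorphism which maps an ideal $I$ isomorphically onto an ideal of $B$. Let $F$ be a torsion sheaf on $\Spec A$ which vanishes on $\Spec A/I$. Then $R\Gamma(\Spec A,F)\to R\Gamma(\Spec B,F)$ is an isomorphism.

\begin{proof}[Proof of Theorem \ref{thmC}]
By noetherian induction on the support of $F$, it suffices to prove the following. Let $V\not\subset D$ be a subvariety, of dimension $n$, and put $f=n-\nd_V(D)$. Then every nonempty open subset of $V\cap U$ contains a nonempty open subset $O$ such that
\begin{equation}\label{generic}
H^i(V\cap U,j_!F)=0\quad\text{for } i>n+f
\end{equation}
for all torsion sheaves $F$ on $O$. Here and below, $j$ denotes an open immersion of $O$.

Take $\widehat V$, $\phi$ and $\Theta$ from Lemma \ref{cao}. By Kodaira's lemma, there are $a>0$ and an effective Cartier divisor $E$ on $\widehat V$ such that $a(D+\Theta)-E$ is ample. We can make $E$ contain any prescribed proper closed subset. So we may assume that $O=\widehat V\setminus(D\cup E)$ maps isomorphically onto an open subset of the given one. Let $\iota:\widehat U=\widehat V\setminus D\to\widehat V$ be the inclusion, an affine morphism. As $\widehat U\to V\cap U$ is proper, it is enough to prove \eqref{generic} on $\widehat U$.

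For $m\geq a$, put $\mathcal H_m=\OO(mD-E)\subset\iota_*\OO_{\widehat U}$. Because $D$ is nef, every $\mathcal H_m$ is $\phi$-ample. Let $\mathcal R_m\subset\iota_*\OO_{\widehat U}$ be the $\OO_{\widehat V}$-subalgebra generated by $\mathcal H_m$, and let
\[
U_m=\Spec_{\widehat V}\mathcal R_m\ \subset\ \Spec_{\widehat V}\Sym\mathcal H_m.
\]
This is an integral closed subscheme of dimension $n$. Its part over $O$ is a copy of $O$, which avoids the zero section.

Since $\mathcal H_m$ is $\phi$-ample, the natural map from $\Spec_{\widehat V}\Sym\mathcal H_m$ to the relative cone
\[
C_m=\Spec_{\PP^f}\bigoplus_{r\geq0}\phi_*\mathcal H_m^{\otimes r}
\]
is proper, and it is an open immersion off the zero section. So its restriction $\rho:U_m\to C_m$ is proper and quasi-finite on $O$. Hence $R\rho_*j_!F$ is a single sheaf, supported on $\rho(U_m)$. The scheme $\rho(U_m)$ has dimension $n$ and is affine over $\PP^f$, so it is covered by $f+1$ affine open sets. Artin's vanishing theorem and Mayer--Vietoris give
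\[
H^i(U_m,j_!F)=0\quad\text{for }i>n+f.
\]

The algebras $\mathcal R_m$ increase with $m$. Their union is $\mathcal R=\OO_{\widehat V}+\mathcal I$, where
\[
\mathcal I=\bigcup_m\mathcal H_m=\iota_*\OO_{\widehat U}(-E).
\]
\'Etale cohomology commutes with limits along affine transition maps. So the same vanishing holds on $U_\infty=\Spec_{\widehat V}\mathcal R$.

Finally, $\mathcal I$ is an ideal of both $\mathcal R$ and $\iota_*\OO_{\widehat U}$, and it is the unit ideal over $O$. Excision, applied over affine open subsets of $\widehat V$, gives $H^i(U_\infty,j_!F)\cong H^i(\widehat U,j_!F)$. This proves \eqref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(2)]
Let $U=X\setminus Y$. By Theorem \ref{thmC}, $H^i(U,\ZZ/\ell^a)=0$ for $i>n$. By Poincar\'e duality, $H^i_c(U,\ZZ/\ell^a)=0$ for $i<n$. The long exact sequence of the pair $(X,Y)$ gives the result.
\end{proof}

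\begin{rmk}
Over $\CC$ the groups $H^i_c(U,\ZZ)$ are finitely generated and all primes $\ell$ are available. So Theorem \ref{thmA}(2) holds there with integer coefficients.
\end{rmk}

\section{Examples and further discussions}\label{sec ex}

\subsection{Necessity of the numerical condition}

\begin{prop}\label{converse}
A nef line bundle $L$ on $X$ is numerically semismall if and only if $L^{n-2k}:\MR^k(X)\to\MR^{n-k}(X)$ is bijective for all $k\leq n/2$. If $\operatorname{char}\kk=0$, or $L$ is semiample, or $n\leq3$, this is also equivalent to the hard Lefschetz property on $H^*(X)$.
\end{prop}
\begin{proof}
Sufficiency follows from Proposition \ref{realkernel} with $T$ a point, and from Theorem \ref{thmA}. Conversely, let $V$ have codimension $c$, with $\nd_V(L)<j=n-2c$. Let $h:\widetilde V\to X$ be an alteration of $V$.

Let $s$ be maximal with $(h^*L)^s\neq0$ in $\MR(\widetilde V)$. Then $1$ is a nonzero element of degree zero in $\MR(\widetilde V)_{L,s}$, and so it is primitive. Theorem \ref{AHL} gives $s\leq\nd_{\widetilde V}(h^*L)=\nd_V(L)$. Hence $L^j$ kills the nonzero class $[V]\in\MR^c(X)$.

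In the three special cases, $L^j[V]$ also vanishes in $H^*(X)$. The first two are as in the proof of Theorem \ref{thmB}(2). If $n\leq3$, then either $V=X$ and $L^n=0$, or $j=1$ and $h^*L$ is a numerically trivial divisor class.
\end{proof}

\begin{exmple}
On a threefold in any characteristic, a nef line bundle satisfies hard Lefschetz on $H^*(X)$ if and only if it is big and is numerically trivial on no prime divisor. This extends the toy example of \cite[Section 6.1]{HX} to the whole of $\ell$-adic cohomology.

Such bundles need not be semiample, even over $\Fp$. Totaro \cite{To} constructed a nef line bundle $L_0$ of numerical dimension one on a surface $S$ over $\Fp$ which is not semiample. For $A$ ample on $S$, the class $\xi$ on $\PP(L_0\oplus A)$ is big and nef, and it restricts to $L_0$ on the section in the class $\xi-A$. On any other prime divisor it is the sum of the pullback of $A$ and an effective class. So $\xi$ is numerically semismall and not semiample. The same is true of its pullback to any smooth finite cover.
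\end{exmple}

\begin{exmple}
If $L$ is big and nef and its null locus has dimension at most $n/2$, then $L$ is numerically semismall. Both Lefschetz theorems therefore hold for $L$.
\end{exmple}

\subsection{Supercritical collections}
For line bundles, the case $d=2$ contains the algebraic conjecture of \cite[Conjecture 1.7]{HX}, which was posed over an arbitrary algebraically closed field.

\begin{cor}
Let $n\geq3$, and let $L_1,\dots,L_{n-2}$ be nef line bundles with $\nd_X(L_I)\geq|I|+2$ for all nonempty $I$. Then the kernel of $\LL:N^1(X)_\RR\to N^{n-1}(X)_\RR$ is spanned by the prime divisors that it contains.
\end{cor}
\begin{proof}
On $\MR^1(X)$, the form $\chi(\int\LL xy)$ is a limit of positive multiples of forms pulled back from smooth complete intersection surfaces. So it has at most one positive eigenvalue. It is positive on an ample class $A$, by the non-vanishing criterion of \cite[Section 3]{HX}. A class $\alpha$ in the kernel is isotropic and orthogonal to $A$, so it lies in the radical of this form. Thus $\LL\alpha=0$ in $\MR(X)$. By Proposition \ref{realkernel}, $\alpha$ is a combination of $2$-deficient prime divisors $D$. For these, $\LL\cdot D$ is a pseudoeffective curve class of degree zero, hence numerically trivial.
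\end{proof}

\subsection{What remains open}
We have not shown that $\chi$ is injective, or that a motivated class vanishing in $\MR(X)$ vanishes in $H^*(X)$. For this reason Theorem \ref{thmD} does not give the definiteness in Grothendieck's conjecture. For the same reason, in characteristic $p$ and dimension at least four, we obtain the converse to Theorem \ref{thmA}(1) on $H^*(X)$ only when the degree zero cycles $L^j\cdot V$ above are homologically trivial. The remaining point is the following special case of the conjectured equality of numerical and homological equivalence.

\begin{ques}
In characteristic $p$, does a product of nef divisor classes of degree zero vanish in $\ell$-adic cohomology?
\end{ques}

\end{document}
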